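\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{deff}[lem]{Definition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\mcA{\mathcal{A}}
\def\mcE{\mathcal{E}}
\def\mcR{\mathcal{R}}
\def\mcW{\mathcal{W}}
\def\bQ{\mathbf{Q}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title{Critical ground states on the icosahedral quasicrystal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We place a monotone radial potential at each vertex of the three-dimensional Ammann--Kramer tiling, and prove that the ground states of the resulting Schr\"odinger operator are critical at every nonzero coupling. They are not square integrable, and on every ball the ratio of their maximum to their minimum lies between two positive powers of the radius. Moreover, the effective mass at the bottom of the spectrum is infinite.
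\end{abstract}

\maketitle

\section{Introduction}
The discovery of icosahedral alloys by Shechtman, Blech, Gratias and Cahn \cite{SBGC} raised the problem of describing an electron in a quasicrystal. Wave functions in a crystal are extended, while strong disorder localizes them exponentially. Since the work of Kohmoto and Sutherland \cite{KS} in 1986, wave functions in quasicrystals have been expected to be \textit{critical}: neither extended nor localized, with amplitudes that vary as a power of the distance.

In one dimension this picture has been confirmed. For the Fibonacci Hamiltonian, S\"ut\H{o} \cite{Suto} excluded eigenvalues, and Iochum and Testard \cite{IT} obtained power-law bounds for solutions. The proofs rest on transfer matrices; see the survey \cite{DEG}. One-dimensional results also give access to separable models in higher dimensions \cite{TS}.

Much less is known in the plane. In 1986, Sutherland \cite{Suth} wrote down a self-similar function on the Penrose tiling and tuned a potential so that this function is the ground state. In 2014, Kalugin and Katz \cite{KK} proposed that the ground states of the standard models on the Penrose and Ammann--Beenker tilings have a similar form, namely a quasi-periodic function times the exponential of a height function. Their ansatz is supported by numerical and variational computations, and states of this form are critical \cite{Mace}; see \cite{YT} for recent work. Rigorous results on these models concern mainly the integrated density of states and finitely supported eigenfunctions \cite{DEFM,DEG}.

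For the icosahedral quasicrystal, even the numerical evidence is inconclusive. Rieth and Schreiber \cite{RS} observed power-law behaviour on the Penrose tiling, but not on its three-dimensional counterpart, the Ammann--Kramer tiling. The theory of smooth quasi-periodic potentials points in other directions. There one finds an extended ground state at small coupling \cite{Kozlov}, extended states at high energy \cite{KPS}, and, for lattice operators, localization at large coupling \cite{Bourgain}. It is therefore natural to ask whether critical states occur in three dimensions, and whether they give way to extended or localized states as the coupling varies.

In this paper, we answer both questions at the bottom of the spectrum. Let $\Lambda_\theta\subset\R^3$ be the vertex set of the Ammann--Kramer tiling with a regular phase $\theta$ (see Section \ref{section2}). Throughout, $v:\R^3\to\R$ is a bounded, compactly supported, monotone function of $|x|$ that is not almost everywhere zero. These conditions are unchanged when $v$ is multiplied by a nonzero constant of either sign. Set
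\[
H_\theta=-\Delta+V_\theta,\qquad V_\theta(x)=\sum_{m\in\Lambda_\theta}v(x-m).
\]
The bottom $E_0$ of the spectrum does not depend on $\theta$. A \textit{ground state} is a positive solution of $H_\theta\psi=E_0\psi$ on $\R^3$; one always exists \cite[Theorem C.8.1]{Simon}. We write $\lambda_\theta(B)$ for the lowest Dirichlet eigenvalue of $H_\theta$ in $B$, and $\mathsf N$ for the integrated density of states.

\begin{thm}\label{thm1}
There are positive constants $a,A,c,C$, depending only on $v$, such that the following hold for every regular $\theta$ and every ball $B$ of radius $R\geq2$.

$(1)$. Every ground state $\psi$ satisfies $\psi\notin L^2(\R^3)$ and
\begin{equation}\label{e:1.1}
cR^{a}\leq\frac{\sup_B\psi}{\inf_B\psi}\leq R^{A}.
\end{equation}

$(2)$. $R^{-A}\leq\lambda_\theta(B)-E_0\leq CR^{-2-2a}$.

$(3)$. $c\,\eps^{3/(2+2a)}\leq \mathsf N(E_0+\eps)\leq C\eps^{3/A}$ for $0<\eps\leq1$.
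\end{thm}

For a periodic potential, the ratio in \eqref{e:1.1} is bounded, $\lambda(B)-E_0\asymp R^{-2}$ and $\mathsf N(E_0+\eps)\asymp\eps^{3/2}$. So (2) says that the effective mass is infinite, and (3) says that the van Hove law fails, however weak the potential. To our knowledge, this is the first proof of criticality for a non-separable three-dimensional quasicrystal. We do not determine the exponents, and we make no claim about higher energies, uniqueness of the ground state, or the product form of \cite{KK}.

The proof uses the following feature of the tiling. A small change of phase moves vertices along planes (compare \cite{Katz}), and each such move has the same local effect as a reflection of the whole tiling. Folding paths across mirrors is the method of Barlow and Bass \cite{BB89,BB99} on Sierpi\'nski carpets. Cao, Qiu and Wang \cite{CQW} folded across mirrors whose two sides carry different weights, as they do here for the weight $\psi^2$. Bourdon and Kleiner \cite{BK} folded curves with bounded distortion on boundaries of Coxeter groups. For the lower bound in \eqref{e:1.1}, we use the comparison underlying the moving plane method \cite{GNN} to show that the effective diffusivity loses a fixed fraction at each scale. Such a loss was studied by Ben Arous and Owhadi \cite{BO} for sums of periodic potentials.

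The paper is arranged as follows.

Section \ref{section2} describes the quasicrystal and its mirrors.

Section \ref{section3} compares solutions for different phases by folding. Section \ref{section4} proves a Harnack inequality with polynomial constant, and shows that ground states are not square integrable.

Section \ref{section5} contains the energy estimates that rule out extended ground states. Theorem \ref{thm1} is deduced in Section \ref{section6}.

\section{Notation}\label{section2}
Let $\tau=(1+\sqrt5)/2$. A prime denotes the conjugation of $\Q(\tau)$, so $\tau'=-1/\tau$. It is applied entrywise to vectors and matrices. Constants $c,C>0$ may change from line to line. They depend only on $v$ and on any constant $K$ in the statement being proved. Since $R\geq2$, constant factors can be absorbed into $R^C$.

\begin{deff}
Consider the icosahedron with vertices $(\pm1,\pm\tau,0)$, $(0,\pm1,\pm\tau)$, $(\pm\tau,0,\pm1)$. Let $M\subset\Z[\tau]^3$ be the additive group generated by the vertices, let $G\subset O(3)$ be the symmetry group, and let $\mcR=Ge_1$. The \textit{window} is the rhombic triacontahedron
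\[
W=\{y\in\R^3:\ y\cdot n'\leq\tau\hbox{ for all }n\in\mcR\}.
\]
We call $\theta\in\R^3$ \textit{regular} if $\theta\cdot n'\notin\Z[\tau]$ for all $n\in\mcR$, and then set
\[
\Lambda_\theta=\{m\in M:\ m'-\theta\in W\}.
\]
\end{deff}

If $\pm a_1,\dots,\pm a_6$ are the vertices, then $W=\{\sum s_ia_i':|s_i|\leq\frac12\}$. So this is the usual projection from $\Z^6$ \cite{BG,KN}. All phases below are regular.

The group $G$ is the reflection group of type $H_3$, and $\mcR$ consists of the $30$ unit normals of its $15$ reflections. A proper reflection subgroup contains at most $5$ reflections. In particular, a plane through $0$ contains at most $10$ vectors of $\mcR$, and the same holds for $\mcR'$.

\begin{deff}
$(1)$. A \textit{mirror} is a plane $\{x\cdot n=t\}$ with $n\in\mcR$ and $t\in\Z[\tau]$. If $\sigma$ is the reflection in it, we denote the mirror by $P_\sigma$ and set $P'_\sigma=\{y\cdot n'=t'\}$. We say that $\sigma$, or its mirror, \textit{separates} the phases $\theta$ and $\eta$ if $P'_\sigma$ does.

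$(2)$. Fix $r_0>1$ with $\supp v\subset B(0,r_0-1)$. The \textit{slab} of $\sigma$ is $S_\sigma=\{x:\dist(x,P_\sigma)\leq r_0\}$.

$(3)$. Let $\Gamma$ be the group generated by the reflections in all mirrors.
\end{deff}

Since $2\Z[\tau]n\subset M$, each $\gamma\in\Gamma$ has the form $\gamma x=gx+m$ with $g\in G$ and $m\in M$. The group $\Gamma$ permutes the mirrors and contains the translations by $2\Z[\tau]^3$. Put $\gamma'y=g'y+m'$, so that $\sigma'$ is the reflection in $P'_\sigma$. From $g'W=W$ we get $\Lambda_{\gamma'\theta}=\gamma\Lambda_\theta$, and hence
\begin{equation}\label{e:2.1}
V_{\gamma'\theta}\circ\gamma=V_\theta.
\end{equation}

The set $\{(t,t'):t\in\Z[\tau]\}$ is a lattice, invariant under $(t,t')\mapsto(\tau t,\tau't')$, and $|tt'|\geq1$ for $t\neq0$. This gives three facts.\smallskip

(A1). We have $|m||m'|\geq1$ for $m\in M\setminus\{0\}$. So the sets $\Lambda_\theta$ are uniformly discrete and $|V_\theta|\leq C$. Also, at most $C(1+r|\theta-\eta|)$ mirrors separating $\theta$ and $\eta$ meet a given ball of radius $r$.

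(A2). If $I,J$ are intervals with $|I||J|\geq C$, then some $t\in\Z[\tau]$ has $t\in I$ and $t'\in J$. So for $x,y\in\R^3$ and $r>0$, some $m\in2\Z[\tau]^3$ has $|m-x|\leq Cr$ and $|m'-y|\leq1/r$.

(A3). Given $x,\theta$ and $r\geq1$, choose an even $k\geq0$ with $\tau^k\asymp r$, and choose $m$ as in (A2) with $y=\theta$. Put $\Phi z=\tau^{-k}(z-m)$ and $\Phi'y=\tau^k(y-m')$. Then $|\Phi x|+|\Phi'\theta|\leq C$, the map $\Phi$ permutes the mirrors, and $(\Phi\gamma\Phi^{-1})'=\Phi'\gamma'\Phi'^{-1}$. We call this \textit{normalizing at} $(x,\theta,r)$. It is useful because only finitely many $\gamma\in\Gamma$ have $|\gamma0|+|\gamma'0|$ below a given bound.

\begin{lem}\label{lemma2.3}
If $m\in\Lambda_\theta\setminus\Lambda_\eta$, then there are $n\in\mcR$ and $t\in\Z[\tau]$ with $\eta\cdot n'<t'<\theta\cdot n'$ and $m\cdot n=t+\tau'$. In particular, $V_\theta=V_\eta$ outside the slabs of the reflections that separate $\theta$ and $\eta$.
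\end{lem}
\begin{proof}
For some $n$ we have $(m'-\theta)\cdot n'<\tau<(m'-\eta)\cdot n'$. Take $t=m\cdot n-\tau'$. It lies in $\Z[\tau]$ because $M$ is $G$-invariant.
\end{proof}

We say that $\theta$ and $\eta$ \textit{differ by a flip on} $B$ if, for some phase $\zeta$ and some reflection $\sigma$,
\begin{equation}\label{e:2.2}
V_\theta=V_\zeta\ \hbox{ and }\ V_\eta=V_\zeta\circ\sigma\ \hbox{ on }B,\qquad V_\theta=V_\eta\ \hbox{ on }B\setminus S_\sigma.
\end{equation}
Part (2) of the next lemma is linear repetitivity, which is studied for general polytopal windows in \cite{KW}.

\begin{lem}\label{lemma2.4}
Let $B=B(x,r)$ with $r\geq1$, and let $\theta,\eta$ be phases.

$(1)$. There is an integer $C_0=C_0(v)$ such that one can pass from $\theta$ to $\eta$ by at most $C_0(1+r|\theta-\eta|)$ flips on $B$. Here phases with the same potential on $B$ are identified.

$(2)$. Every ball of radius $Cr$ contains a ball on which $V_\eta$ is a translate of $V_\theta|_B$. In particular, $E_0$ does not depend on the phase.
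\end{lem}
\begin{proof}
The planes $P'_\sigma$ with $S_\sigma\cap B\neq\emptyset$ form a locally finite arrangement. By Lemma \ref{lemma2.3}, $V_\theta|_B$ depends only on the chamber containing $\theta$.

(1). Join the chambers of $\theta$ and $\eta$ by a generic segment. The number of walls crossed is bounded by (A1). If two chambers share a face in $P'_\sigma$, choose $\zeta$ in the first so close to an interior point of that face that $\sigma'\zeta$ lies in the second. Then \eqref{e:2.2} follows from \eqref{e:2.1} and Lemma \ref{lemma2.3}.

(2). The chamber $O$ of $\theta$ is a bounded convex polytope with at most $30$ faces. Each vertex equals $z'$, where $z\in\Q(\tau)^3$ is the intersection of the three corresponding mirrors. So $|z-x|\leq Cr$, and the numbers $z\cdot n$, $n\in\mcR$, have a bounded common denominator over $\Z[\tau]$. Hence, for each plane of the arrangement, $|z'\cdot n'-t'|$ is either $0$ or at least $c/r$. It follows that $O$ contains the ball of radius $c/r$ about the mean of its vertices. By (A2), every ball of radius $Cr$ contains some $m\in2\Z[\tau]^3$ with $\eta+m'\in O$. Then $V_\theta=V_\eta(\cdot-m)$ on $B$.
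\end{proof}

Finally, we recall some standard facts \cite{GT,Simon}. If $u>0$ and $|\Delta u|\leq Cu$ in $B(x,1)$, then $|\nabla\log u(x)|\leq C$. We call this the \textit{local Harnack inequality}. If $u\geq0$ is a solution and $w>0$ is a supersolution of the same Schr\"odinger equation, then $\Div(w^2\nabla(u/w))\geq0$, so $u/w$ obeys the maximum principle. If $u>0$ and $H_\theta u=E_0u$ in a ball $B$, then for compactly supported $f\in H^1(B)$,
\begin{equation}\label{e:2.3}
q_\theta(uf):=\int|\nabla(uf)|^2+(V_\theta-E_0)(uf)^2\,dx=\int|\nabla f|^2u^2dx.
\end{equation}
In particular, if $B$ has radius $R$, then
\begin{equation}\label{e:2.4}
\lambda_\theta(B)-E_0\geq\Big(\frac{\inf_Bu}{\sup_Bu}\Big)^2\frac{\pi^2}{R^2}.
\end{equation}

\section{Folding}\label{section3}
For a ball $B$ and $E<\lambda_\theta(B)$, let $u_{B,E}$ solve $H_\theta u=Eu$ in $B$ with $u=1$ on $\partial B$. It is positive and depends continuously on $E$. Write $u_B=u_{B,E_0}$. The goal of this section is the following estimate.

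\begin{thm}\label{theorem3.1}
If $B$ has radius $R\geq2$, then $R^{-C}\leq u_B\leq R^C$ and $\lambda_\theta(B)-E_0\geq R^{-C}$.
\end{thm}

\subsection{Counting folds}
If $\sigma$ separates $\theta$ and $\eta$, then
\begin{equation}\label{e:3.1}
|\theta-\eta|^2-|\theta-\sigma'\eta|^2=4\dist(\theta,P'_\sigma)\dist(\eta,P'_\sigma)>0.
\end{equation}
So reflecting across a mirror along which two potentials disagree brings their phases closer. We first show that this happens at an exponential rate.

\begin{lem}\label{lemma3.2}
Let $R\geq2$. Suppose that points $x_0,\dots,x_N$, reflections $\sigma_1,\dots,\sigma_N$ and phases $\theta,\eta_0$ are given. Put $\eta_j=\sigma_j'\eta_{j-1}$ and $\delta_j=|\theta-\eta_j|$. Assume that $\delta_0\leq1$ and that, for $1\leq j\leq N$, the reflection $\sigma_j$ separates $\theta$ and $\eta_{j-1}$,
\[
x_j\in S_{\sigma_j},\quad\hbox{and}\quad|x_j-x_{j-1}|\leq K\min\{R,1/\delta_{j-1}\}.
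\]
Then $N\leq C\log R$ and $\sum_j|x_j-x_{j-1}|\leq CR$.
\end{lem}
\begin{proof}
By \eqref{e:3.1}, $\delta_j$ is strictly decreasing. Let $N_0=|G|^2$. We claim that
\begin{equation}\label{e:3.2}
\delta_{j+N_0}\leq(1-c)\delta_j\quad\hbox{ for }j\leq N-N_0.
\end{equation}
If not, there is a sequence of configurations with $N=N_0$ and $\delta_{N_0}/\delta_0\to1$. Normalize each at $(x_0,\theta,1/\delta_0)$. The reflections then lie in a fixed finite set. Along a subsequence they are constant, $\theta\to\bar\theta$, and $\eta_j\to\bar\eta_j$. By \eqref{e:3.1}, each $\sigma_j'$ fixes $\bar\theta$ or $\bar\eta_{j-1}$.

Let $\Gamma_1=\{\gamma:\gamma'\bar\theta=\bar\theta\}$ and $\Gamma_2=\{\gamma:\gamma'\bar\eta_0=\bar\eta_0\}$. These groups contain no nonzero translation, so each has at most $|G|$ elements. By induction, $\sigma_j\cdots\sigma_1\in\Gamma_1\Gamma_2$. Indeed, if $\sigma_{j-1}\cdots\sigma_1=\alpha\beta$ with $\alpha\in\Gamma_1$ and $\beta\in\Gamma_2$, then $\bar\eta_{j-1}=\alpha'\bar\eta_0$, so either $\sigma_j\in\Gamma_1$ or $\alpha^{-1}\sigma_j\alpha\in\Gamma_2$. Hence two of the products with $0\leq j\leq N_0$ coincide. This contradicts the strict decrease of $\delta_j$, and proves \eqref{e:3.2}.

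Next let $j\leq N-|G|$. Comparing linear parts, we find $j\leq i<l\leq j+|G|$ such that $\sigma_l\cdots\sigma_{i+1}$ is the translation by some $m\in M$. Here $m'=\eta_l-\eta_i$, so $0<|m'|\leq2\delta_j$. All these mirrors pass within $CR$ of $x_j$, so $|m|\leq CR$. By (A1), $\delta_j\geq c/R$. Together with \eqref{e:3.2}, this gives both conclusions.
\end{proof}

\subsection{Comparing solutions}
In the next lemma, $D$ and $\tilde D$ are open balls or $\R^3$.

\begin{lem}\label{lemma3.3}
Let $R\geq2$, $|\theta-\eta|\leq1$, $E\in\R$ and $x\in D\cap\tilde D$. Let $u\geq0$ and $w>0$ be continuous on the closures of $D$ and $\tilde D$ respectively, with
\[
H_\theta u=Eu\ \hbox{ in }D,\qquad H_\eta w\geq Ew\ \hbox{ and }\ |\nabla\log w|\leq K\ \hbox{ in }\tilde D.
\]
In each of the two cases below, there are $y\in\overline D$ and $\gamma\in\Gamma$, with $\gamma y$ in the closure of $\tilde D$, such that
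\begin{equation}\label{e:3.3}
\frac{u(x)}{w(x)}\leq R^C\frac{u(y)}{w(\gamma y)},\qquad|y-x|+|\gamma y-x|\leq CR,
\end{equation}
and such that the stated additional property holds.

$(1)$. If $D$ or $\tilde D$ has radius at most $R$, then $y\in\partial D$ or $\dist(\gamma y,\partial\tilde D)\leq2r_0$.

$(2)$. If $D=\tilde D=\R^3$, then $|\gamma'\theta-\eta|\leq1/R$.
\end{lem}
\begin{proof}
Start with $x_0=x$ and $\gamma_0=\mathrm{id}$. Suppose that $\gamma_j=\sigma_1\cdots\sigma_j$ and $x_j\in D\cap\gamma_j^{-1}\tilde D$ have been chosen. By \eqref{e:2.1}, $w\circ\gamma_j$ is a supersolution for the phase $\eta_j=(\gamma_j')^{-1}\eta$. Put $\delta_j=|\theta-\eta_j|$. In case (2), if $\delta_j\leq1/R$, stop with $(y,\gamma)=(x_j,\gamma_j)$.

Let $O$ be $D\cap\gamma_j^{-1}\tilde D$ with the slabs of all reflections separating $\theta$ and $\eta_j$ removed. Each component of $O$ has diameter at most $C\min\{R,1/\delta_j\}$. Indeed, $\mcR$ is not covered by two planes, so by compactness there are three independent $n\in\mcR$ with $|(\theta-\eta_j)\cdot n'|\geq c\delta_j$. By (A2), the separating mirrors with such a normal have gaps at most $C/\delta_j$.

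If $x_j\notin O$, put $z=x_j$. Otherwise, since $V_\theta=V_{\eta_j}$ on $O$, the maximum principle gives a boundary point $z$ of the component of $x_j$ with
\[
u(z)/w(\gamma_jz)\geq u(x_j)/w(\gamma_jx_j).
\]
If $z\in\partial D$ or $\dist(\gamma_jz,\partial\tilde D)\leq2r_0$, stop with $(y,\gamma)=(z,\gamma_j)$. If not, $z$ lies in the slab of a separating reflection $\sigma_{j+1}$, and we put $x_{j+1}=z$. Since $|\gamma_{j+1}z-\gamma_jz|\leq2r_0$, we have $\gamma_{j+1}z\in\tilde D$ and $w(\gamma_{j+1}z)\leq Cw(\gamma_jz)$.

By Lemma \ref{lemma3.2}, the construction stops after at most $C\log R$ steps, of total length at most $CR$. This gives \eqref{e:3.3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem3.1}]
For the upper bound, let $E_0-1<E<E_0$ and $w=\int_0^\infty e^{-t(H_\theta-E)}1\,dt$. The exponential growth rate of the semigroup is the same on $L^\infty$ and $L^2$ \cite[Theorem B.5.1]{Simon}, so $w$ is bounded. Also $(H_\theta-E)w=1$ and $w\geq c$, so $|\nabla\log w|\leq C$ uniformly in $E$. Pick $z$ with $w(z)\leq2\inf w$. Given $x\in B$, choose $m$ by (A2) with $|x+m-z|\leq C$ and $|m'|\leq1$. Apply Lemma \ref{lemma3.3}-(1) to $u_{B,E}$ and $w(\cdot+m)$, with $\eta=\theta-m'$ and $\tilde D=\R^3$. Then $y\in\partial B$, so
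\[
u_{B,E}(x)\leq R^Cw(x+m)/\inf w\leq R^C.
\]
Now let $E\uparrow E_0$.

For the lower bound, take a ball $D$ so large that $E:=\lambda_\theta(D)$ is less than $\lambda_\theta(B)$ and $E_0+1$. Let $u$ be the positive Dirichlet eigenfunction of $D$, with maximum $u(x)=1$, and let $w=u_{B,E}$. Comparison with exponentials of linear functions gives
\begin{equation}\label{e:3.4}
w(z)\geq\exp(-C\dist(z,\partial B))\quad\hbox{ for }z\in B.
\end{equation}
So it suffices to consider $z$ whose distance from $\partial B$ exceeds a large constant. Choose $m$ with $|x+m-z|\leq C$ and $|m'|\leq1$. Apply Lemma \ref{lemma3.3}-(1) to $u$ and $w(\cdot+m)$, where $\tilde D+m$ is concentric with $B$ and has radius $R-1$. By \eqref{e:3.3}, $u(y)>0$, so $y\notin\partial D$. Hence $w(\gamma y+m)\geq c$ by \eqref{e:3.4}, and \eqref{e:3.3} gives $w(z)\geq cw(x+m)\geq R^{-C}$. Now let $D\uparrow\R^3$, so that $E\downarrow E_0$.

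The eigenvalue bound follows from \eqref{e:2.4}.
\end{proof}

\section{Harnack Inequality}\label{section4}
This section shows that ground states are not localized.

\begin{thm}\label{theorem4.1}
Let $\psi$ be a ground state of $H_\theta$.

$(1)$. If $R\geq2$ and $|x-z|\leq R$, then $\psi(x)\leq R^C\psi(z)$.

$(2)$. $\psi\notin L^2(\R^3)$.
\end{thm}

\subsection{Reflecting paths}
Let $P^x$ be the law of Brownian motion with generator $\Delta$. On paths $\omega:[0,T]\to\R^3$, define the measure
\[
\bQ_\theta(d\omega)=\exp\Big(-\int_0^T(V_\theta(\omega_s)-E_0)\,ds\Big)\int_{\R^3}P^x(d\omega)\,dx.
\]
It is invariant under time reversal. Let $B$ be a ball of radius between $1$ and $CR$. Let $\hat P^x$ be the law of Brownian motion with the bounded drift $2\cdot1_B\nabla\log u_{2B}$. For a set $\mcA$ of paths that stay in $B$, the Doob transform and Theorem \ref{theorem3.1} give
\begin{equation}\label{e:4.1}
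R^{-C}\int_B\hat P^x(\mcA)\,dx\leq\bQ_\theta(\mcA)\leq R^C\int_B\hat P^x(\mcA)\,dx.
\end{equation}

\begin{lem}\label{lemma4.2}
Let $R\geq2$ and $K\geq1$. Suppose that, for some $T$, the paths that start in $B(y,1)$, end in $B(z,1)$ and stay in $B(y,KR)$ have $\bQ_\theta$-measure at least $R^{-K}$. If $|\theta-\eta|\leq K/R$, then every ground state $w$ of $H_\eta$ satisfies
\[
R^{-C}\leq w(y)/w(z)\leq R^C.
\]
\end{lem}
\begin{proof}
Let $\mcW_k$ be the set of paths from $B(y,1)$ to $B(z,1)$ that can be cut into at most $k$ pieces of diameter at most $2KR$. These paths stay in $B_k=B(y,3kKR)$. By assumption, $\bQ_\theta(\mcW_1)\geq R^{-K}$.

First we treat one flip. Suppose that $\theta_1,\theta_2$ differ by a flip on $B_l$ with reflection $\sigma$, that $k+2\leq l$, and that $\bQ_{\theta_1}(\mcW_k)\geq R^{-b}$. We claim that
\begin{equation}\label{e:4.2}
\bQ_{\theta_2}(\mcW_{k+2})\geq R^{-b_1},\quad\hbox{ with }b_1=b_1(b,l,K,v).
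\end{equation}
Let $\hat\omega$ be obtained from $\omega$ by reflecting the part between its first and last visits to $P_\sigma$, and let $\hat\omega=\omega$ if there is no visit. By the reflection principle and time reversal, this involution preserves $\int P^xdx$. It maps $\mcW_k$ into $\mcW_{k+2}$. Let $s(\omega)$ be the time that the unreflected part of $\omega$ spends in $S_\sigma$. By \eqref{e:2.2},
\[
\Big|\int_0^TV_{\theta_2}(\hat\omega_s)\,ds-\int_0^TV_{\theta_1}(\omega_s)\,ds\Big|\leq Cs(\omega)\quad\hbox{ for }\omega\in\mcW_k.
\]
A Brownian motion with bounded drift, started in $S_\sigma$, hits $P_\sigma$ within unit time with probability at least $c$. So the time it spends in $S_\sigma$ before hitting $P_\sigma$ has an exponential tail. By \eqref{e:4.1} and time reversal, $\bQ_{\theta_1}(\mcW_k\cap\{s(\omega)>s\})\leq R^Ce^{-cs}$, where $C$ may depend on $l$. Taking $s$ to be a large multiple of $\log R$ makes this less than $\frac12R^{-b}$, and \eqref{e:4.2} follows.

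Next let $|\theta_1-\theta_2|\leq(12C_0KR)^{-1}$ and $l=2k+4C_0$. By Lemma \ref{lemma2.4}-(1), these phases are joined by $N\leq C_0+l/4$ flips on $B_l$. Since $k+2N\leq l$, repeated use of \eqref{e:4.2} turns a polynomial lower bound for $\bQ_{\theta_1}(\mcW_k)$ into one for $\bQ_{\theta_2}(\mcW_l)$. A bounded number of such steps leads from $\theta$ to $\eta$. So $\bQ_\eta(\mcW_l)\geq R^{-C}$ for some $l$.

By the Feynman--Kac formula and the local Harnack inequality,
\[
Cw(y)\geq\int_{B(y,1)}w\,dx\geq\int_{\mcW_l}w(\omega_T)\,\bQ_\eta(d\omega)\geq R^{-C}w(z).
\]
Time reversal gives the opposite bound.
\end{proof}

\subsection{Approximate symmetries}
We now compare the values of a ground state at two points whose surroundings nearly agree.

\begin{prop}\label{prop4.3}
Let $R\geq2$, and let $\gamma\in\Gamma$ satisfy $|\gamma y-y|\leq KR$ and $|\gamma'\theta-\theta|\leq K/R$. Then every ground state $\psi$ of $H_\theta$ satisfies $\psi(y)\leq R^C\psi(\gamma y)$.
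\end{prop}
\begin{proof}
Let $K_1$ be a large absolute constant. Consider the process $\hat P$ associated with $B(y,K_1R+1)$, started uniformly in $B(y,1)$. By \eqref{e:4.1} and Theorem \ref{theorem3.1}, it remains in $B(y,K_1R)$ until time $t$ with probability at most $R^C\exp(-tR^{-C})$. Hence there is $y_1\in\partial B(y,K_1R)$ such that, with probability at least $c$, it first leaves $B(y,K_1R)$ before time $R^C$ and does so through $B(y_1,R)$.

Let $\Sigma$ be the set of reflections $\sigma$ such that $B(y,R)$ and $B(y_1,R)$ lie on opposite sides of $P_\sigma$, and $\dist(\theta,P'_\sigma)\leq2/R$. Fix $\sigma\in\Sigma$. On the event above, the process hits $P_\sigma$ before it leaves. So there are an integer $T$ and a point $z\in P_\sigma$ such that, with probability at least $R^{-C}$, this hit occurs in $B(z,\frac12)$ during $[T-1,T)$. With conditional probability at least $c$, the process then moves less than $\frac12$ during the next unit of time. By \eqref{e:4.1}, Lemma \ref{lemma4.2} applies to $y$ and $z$.

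Let $\beta\in\Gamma$ satisfy $|\beta'\theta-\theta|\leq C/R$. Then $\psi\circ\beta$ and $\psi\circ\beta\sigma$ are ground states for phases within $C/R$ of $\theta$, and they agree at $z$. Lemma \ref{lemma4.2} gives
\begin{equation}\label{e:4.3}
\psi(\beta y)\leq R^C\psi(\beta\sigma y)\quad\hbox{ for }\sigma\in\Sigma.
\end{equation}

We claim that $\Sigma$ generates $\Gamma$. By compactness, at least $10$ of the $15$ pairs $\pm n$ satisfy $|n\cdot(y_1-y)|\geq c_0K_1R$, with $c_0>0$ absolute. Fix such an $n$, and choose $k$ with $R\leq\tau^k<\tau R$. If $K_1$ is large, (A2) gives $t$ such that the reflections in $\{x\cdot n=s\}$ belong to $\Sigma$ for $s=t,\ t+\tau^k,\ t+\tau^{k+1}$. They generate the translations by $2\tau^k\Z[\tau]n=2\Z[\tau]n$, and hence all reflections with normal $n$. The linear parts of these ten families generate $G$, which is transitive on $\mcR$. By conjugation, the group generated by $\Sigma$ contains every reflection, as claimed.

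After normalizing at $(y,\theta,R)$, there are only finitely many possibilities for the pair $(\Sigma,\gamma)$. So $\gamma=\sigma_1\cdots\sigma_l$ with $\sigma_i\in\Sigma$ and $l\leq C$. Apply \eqref{e:4.3} with $\beta=\sigma_1\cdots\sigma_{i-1}$ and $\sigma=\sigma_i$, for $i=1,\dots,l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem4.1}-(1)]
Choose $m\in2\Z[\tau]^3$ with $|x+m-z|\leq C$ and $|m'|\leq1$. Apply Lemma \ref{lemma3.3}-(2) to $u=\psi$ and $w=\psi(\cdot+m)$, with $\eta=\theta-m'$. The element $\beta=\gamma+m$ of $\Gamma$ satisfies $|\beta y-y|\leq CR$ and $|\beta'\theta-\theta|\leq1/R$. By \eqref{e:3.3} and Proposition \ref{prop4.3},
\[
\frac{\psi(x)}{\psi(z)}\leq C\frac{\psi(x)}{\psi(x+m)}\leq R^C\frac{\psi(y)}{\psi(\beta y)}\leq R^C.\qedhere
\]
\end{proof}

\subsection{Absence of a bound state}
For part (2) we need a comparison that loses only a constant factor.

\begin{lem}\label{lemma4.4}
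Let $B$ have radius $R\geq1$, and let $|\theta-\eta|\leq K/R$. There is a Lipschitz function $\rho$ on $B$ with $c\leq\rho\leq C$ such that $q_\eta(\rho f)\leq Cq_\theta(f)$ for $f\in H^1_0(B)$.
\end{lem}
\begin{proof}
By Lemma \ref{lemma2.4}-(1), it suffices to treat one flip \eqref{e:2.2}. Let $\hat V=V_\zeta$ on $B\cup\sigma B$, and $\hat V=1+\sup V_\zeta$ elsewhere. Then $\hat V=\hat V\circ\sigma$ outside $S_\sigma$. The operator $-\Delta+\hat V-E_0$ has a strictly positive spectral bottom. Indeed, its essential spectrum lies in $[1,\infty)$, and a positive eigenfunction with eigenvalue at most $0$ would make $q_\zeta$ negative.

Let $u$ be its Green function with pole at a point of $P_\sigma$ far from $B$, and put $\rho=(u\circ\sigma)/u$. By the local Harnack inequality, $c\leq\rho\leq C$ on $\partial S_\sigma$ and on $S_\sigma\cap B$. Outside $S_\sigma$, the functions $u$ and $u\circ\sigma$ are $H^1$ solutions of the same equation, so the comparison principle gives the same bounds there. By \eqref{e:2.3},
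\[
q_\eta(\rho f)=\int|\nabla(f/u)|^2(u\circ\sigma)^2dx\leq Cq_\theta(f).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem4.1}-(2)]
Suppose that $\psi\in L^2$. Then $\psi\to0$ at infinity, by the local Harnack inequality. Put $d\mu=\psi^2dx$. Let $p(R)>0$ be the infimum of $\int|\nabla f|^2d\mu$ over Lipschitz $f$ that are compactly supported in $B(0,R)$ and equal $1$ on $B(0,1)$. Since $p(R)=O(R^{-2})$, there are arbitrarily large $R$ with $p(4R)\leq p(R)/8$. For such $R$, take $f$ admissible for $p(4R)$ with $\int|\nabla f|^2d\mu\leq p(R)/4$.

By (A2), there are six reflections $\sigma_i$ with $|\sigma_i'\theta-\theta|\leq C/R$ whose mirrors bound a box $O$, with $[-R/4,R/4]^3\subset O\subset[-R/2,R/2]^3$. Let $\rho_i$ be given by Lemma \ref{lemma4.4} for $B(0,4R)$ and $\eta=\sigma_i'\theta$. Put $g_i=(\psi\circ\sigma_i)/(\rho_i\psi)$. By \eqref{e:2.3},
\[
\int|\nabla f-f\nabla\log g_i|^2\rho_i^2\,d\mu=q_{\sigma_i'\theta}(\rho_i\psi f)\leq C\int|\nabla f|^2d\mu.
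\]
So $\int f^2|\nabla\log g_i|^2d\mu\leq Cp(R)$.

We have $g_i\geq c$ on $P_{\sigma_i}\cap B(0,4R)$, while $g_i\to0$ uniformly on $B(0,1)$ as $R\to\infty$. So for fixed $L$ and large $R$, the Lipschitz function
\[
F=1_O\cdot\min\big\{1,\ L^{-1}\min_i\log^+(c/g_i)\big\}
\]
equals $1$ on $B(0,1)$. Then $Ff$ is admissible for $p(R)$, and
\[
p(R)\leq2\int|\nabla f|^2d\mu+2\int f^2|\nabla F|^2d\mu\leq\big(\tfrac12+CL^{-2}\big)p(R).
\]
This is false for large $L$.
\end{proof}

\noindent\textbf{Remark.} So far we have used only that $v$ is bounded, compactly supported and $G$-invariant. Monotonicity enters in Lemma \ref{lemma5.2}.

\section{Energy Estimates}\label{section5}
We next show that Dirichlet eigenvalues approach $E_0$ faster than they do in a crystal.

\begin{thm}\label{theorem5.1}
There is $a>0$ such that $\lambda_\theta(B)-E_0\leq CR^{-2-2a}$ for every phase $\theta$ and every ball $B$ of radius $R\geq2$.
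\end{thm}

By Lemma \ref{lemma2.4}-(2), we may fix one phase $\theta$ and one ground state $\psi$ for the whole section. Write
\[
d\mu=\psi^2dx,\qquad\mcE_B(U)=\int_B|\nabla U|^2d\mu,
\]
and call $h$ \textit{harmonic} if $\Div(\psi^2\nabla h)=0$.

\subsection{The two sides of a mirror}
Near an isolated separating mirror, the ground state prefers one side.

\begin{lem}\label{lemma5.2}
There are $c_1,\delta,R_1>0$ with the following property. Let $|\sigma'\theta-\theta|\leq\delta$, $z\in P_\sigma$ and $R\geq R_1$. Suppose that $P_\sigma$ is the only mirror separating $\theta$ and $\sigma'\theta$ that meets $B(z,2R)$. Then one of the two components $B^+$ of $B(z,R)\setminus P_\sigma$ satisfies
\[
g:=\frac{\psi\circ\sigma}{\psi}\geq(1+c_1)h\quad\hbox{ on }\{x\in B^+:\dist(x,P_\sigma)\geq1\},
\]
where $h$ is harmonic in $B^+$ with boundary values $\min\{1,2-2|x-z|/R\}$.
\end{lem}
\begin{proof}
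Applying an element of $G$, we may assume that $P_\sigma=\{x_1=t\}$ and $\theta_1>t'$. Put $Z=\Lambda_\theta\setminus\sigma\Lambda_\theta$. Then
\begin{equation}\label{e:5.1}
V_\theta(x)-V_\theta(\sigma x)=\sum_{m\in Z}\big(v(x-m)-v(x-\sigma m)\big).
\end{equation}
By Lemma \ref{lemma2.3}, all points of $Z\cap B(z,2R-1)$ lie in the single plane $\{x_1=t+\tau'\}$. Since $v$ is a monotone function of $|x|$, the corresponding terms of \eqref{e:5.1} are all non-negative on one of the open half-spaces bounded by $P_\sigma$. Call it $\Pi$. These terms have the same integral over $\Pi$, and it is positive because $v$ differs from each of its nonzero translates. For large $R_1$, no other term contributes on $B(z,3R/2)$.

Each $x\in P_\sigma$ is within distance $C$ of $Z$. To see this, note that the first coordinates of $M$ fill $\Z[\tau]$, and take $m\in M$ with $m_1=t+\tau'$. By (A2), after adding an element of $\{0\}\times2\Z[\tau]^2$, we have $|m-x|\leq C$ and $|(m_2',m_3')-(\theta_2,\theta_3)|\leq\delta$. Then $m'-\theta$ and $m'-\sigma'\theta$ are within $2\delta$ of the centre $\tau e_1$ of a face of $W$. For a small absolute constant $\delta$, the first lies inside $W$ and the second outside. So $m\in Z$.

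Let $B^+=\Pi\cap B(z,R)$. In $\Pi\cap B(z,3R/2)$ we have
\[
-\Div(\psi^2\nabla g)=(V_\theta-V_\theta\circ\sigma)\,g\,\psi^2\geq0,
\]
and $g=1$ on $P_\sigma$. Let $\bar h$ be harmonic in this larger half-ball, with boundary values $\min\{1,3-2|x-z|/R\}$. Then $g\geq\bar h$, and $\bar h\geq h$ on $B^+$.

Let $x\in\overline{B^+}$ with $\dist(x,P_\sigma)=1$. Consider a half-ball of large fixed radius about the projection of $x$ on $P_\sigma$. There $\psi\asymp\psi(x)$ and $g\asymp1$. The function $g-\bar h$ is a non-negative supersolution, whose source is bounded by $C\psi(x)^2$ and includes a term of \eqref{e:5.1}. The interior lower bound for Green functions of uniformly elliptic operators \cite{LSW} gives $g(x)-\bar h(x)\geq c_1$. Hence $g(x)\geq(1+c_1)h(x)$. Since $h=0$ on the spherical part of $\partial B^+$, the maximum principle finishes the proof.
\end{proof}

\subsection{A gain at one scale}
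We deduce that a map close to the identity cannot be almost harmonic.

\begin{prop}\label{prop5.3}
There are $K_2>2$ and $c_2>0$ with the following property. Let $r\geq1$, let $B$ be a ball of radius $K_2r$, and let $U\in H^1(B;\R^3)$ satisfy
\[
|U(x)-x|\leq r,\qquad\mcE_B(U)\leq500\,\mcE_{\frac12B}(U).
\]
Then the harmonic map $\bar U$ with $\bar U-U\in H^1_0(B;\R^3)$ satisfies $\mcE_B(\bar U)\leq(1-c_2)\mcE_B(U)$.
\end{prop}
\begin{proof}
Suppose not. Then there are counterexamples $(B_i,U_i)$ with $K_2=i$ and $c_2=1/i$. By orthogonality, $\mcE_{B_i}(U_i-\bar U_i)\leq\mcE_{B_i}(U_i)/i$.

\textit{Step 1: blow-up.} To \textit{rescale} by $\Phi_ix=(x-x_i)/\ell_i$ means to replace $U_i$ by $\Phi_i\circ U_i\circ\Phi_i^{-1}$, and $\mu$ by a constant multiple $\mu_i$ of $(\Phi_i)_*\mu$. First rescale so that $B_i$ becomes the unit ball and the energy is $1$. Then $\ell_i\to\infty$, and on each compact subset of the unit ball:
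\begin{equation}\label{e:5.2}
\begin{aligned}
&U_i\to\mathrm{id}\hbox{ uniformly, with }\textstyle\int|\nabla U_i|^2d\mu_i\hbox{ bounded};\\
&\textstyle\int\nabla U_i^j\cdot\nabla\varphi_i\,d\mu_i\to0\hbox{ if the }\varphi_i\hbox{ are supported there and }\int|\nabla\varphi_i|^2d\mu_i\hbox{ is bounded}.
\end{aligned}
\end{equation}
Along a subsequence, the matrix-valued measures $(\nabla U_i^j\cdot\nabla U_i^k)_{jk}\,\mu_i$ converge vaguely to a positive semidefinite measure $\mathbf A$. It is nonzero by the assumption on $\frac12B_i$. Taking $\varphi_i=\chi(U_i)$ with $\chi\in C_c^\infty$ shows that $\Div\mathbf A=0$.

A Radon measure has a nonzero tangent measure at almost every point \cite[Theorem 2.5]{Preiss}. Choose such a point for $\tr\mathbf A$ which is also a Lebesgue point of $d\mathbf A/d\tr\mathbf A$. Suitable blow-ups of $\mathbf A$ there converge to $A_0\nu$, where $\nu\neq0$ is a Radon measure on $\R^3$ and $A_0\neq0$ is a constant positive semidefinite matrix. By a diagonal argument, we can change the rescalings so that $\ell_i\to\infty$, \eqref{e:5.2} holds on every compact subset of $\R^3$, and the limit is $A_0\nu$. Each $\Phi_i$ differs by a bounded dilation and translation from a normalization at $(x_i,\theta,\ell_i)$. So, passing to a subsequence and changing $\nu$ accordingly, we may assume that $\Phi_i$ is such a normalization. The phases $\theta_i=\Phi_i'\theta$ are then bounded.

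Fix $\xi\neq0$ in the range of $A_0$. Since $\Div(A_0\nu)=0$, the measure $\nu$ is invariant under translations along $\xi$.

\textit{Step 2: choice of a mirror.} Moving along $\xi$, we find $z\in\supp\nu$ on a mirror not parallel to $\xi$. The reflections whose mirrors contain $z$ generate a finite group $\Gamma_z$, and $\Gamma_z'$ is a finite reflection group. Along a subsequence, all $\theta_i$ lie in one chamber of $\Gamma'_z$. The reflections in the walls of this chamber generate the group \cite[Chapter 1]{Hum}. So one of them, say $\sigma'$, comes from a reflection $\sigma$ whose normal $n$ satisfies $n\cdot\xi\neq0$. In particular, $n\cdot A_0n>0$.

Since $P'_\sigma$ is a wall, no other mirror through $z$ separates $\theta_i$ and $\sigma'\theta_i$. The phases are bounded, so all the separating mirrors belong to one locally finite family. Hence there is $\varrho>0$, independent of $i$, such that $P_\sigma$ is the only one that meets $B(z,2\varrho)$.

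For large $i$, Lemma \ref{lemma5.2} therefore applies to $\Phi_i^{-1}\sigma\Phi_i$ with $R=\varrho\ell_i$. We transfer its functions $g_i,h_i$ to the rescaled picture. Along a subsequence, the half $B^+$ of $B(z,\varrho)$ is fixed. Take $z$ as the origin, let $n$ point into $B^+$, and write $s=x\cdot n$.

\textit{Step 3: the flux through the mirror.} We omit the index $i$. Put $f=U\cdot n$ and $\tilde f=-f\circ\sigma$. Both converge locally uniformly to $s$. The measure $\nu$ is the image of a product $\nu_P\otimes ds$ under $(x,s)\mapsto x+s\xi/(\xi\cdot n)$, where $\nu_P$ is a measure on $P_\sigma$ with $0\in\supp\nu_P$. Fix a non-negative $\chi\in C_c^\infty(B(0,\varrho/4))$ with $\chi(0)>0$, and set
\[
J=(n\cdot A_0n)\int\chi\,d\nu_P>0.
\]
For small $\eps$, take a non-negative $\kappa\in C_c^\infty((0,\eps))$ with $\int\kappa=1$. Put $\Theta(s)=\int_s^\infty\kappa$ and $\phi(x)=\kappa(s)\chi(x)$. Below, $O(\cdot)$ refers to $\eps\to0$, and limits are taken as $i\to\infty$. We have
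\begin{equation}\label{e:5.3}
\begin{aligned}
&\lim\int\phi|\nabla f|^2d\mu=J+O(\eps),\\
&\lim\int\phi\,g^2|\nabla\tilde f|^2d\mu=\lim\int(\phi\circ\sigma)|\nabla f|^2d\mu=J+O(\eps).
\end{aligned}
\end{equation}

Recall that $0\leq h\leq1$, and that $h=1$ on $P_\sigma\cap B(0,\varrho/2)$. Test the equation for $h$ with $(1-h)\chi_1(U)^2$, where $\chi_1\in C_c^\infty(B(0,\varrho/2))$ equals $1$ on $B(0,2\varrho/5)$. This shows that the energy of $h$ in $B^+\cap B(0,\varrho/3)$ is bounded uniformly in $i$.

Now use \eqref{e:5.2} with $\varphi=1_{B^+}(1-h)\Theta(f)\chi(U)$. It gives
\[
\int_{B^+}(1-h)\phi(U)|\nabla f|^2d\mu=\int_{B^+}\Theta(f)\nabla f\cdot\nabla\big((1-h)\chi(U)\big)d\mu+o(1).
\]
The right integrand is supported in $B(0,\varrho/3)\cap\{0\leq s\leq2\eps\}$, which has $\nu$-measure $O(\eps)$. By the Cauchy--Schwarz inequality and \eqref{e:5.3},
\begin{equation}\label{e:5.4}
\liminf\int h\phi|\nabla f|^2d\mu\geq J-O(\sqrt\eps).
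\end{equation}

Finally, use \eqref{e:5.2} with $\varphi=(\tilde f-f)h\,\phi(U)$. Its support stays a fixed distance from $P_\sigma$, and $\ell_i\to\infty$. So $h\leq g/(1+c_1)$ there, by Lemma \ref{lemma5.2}. In particular, $\varphi$ has bounded energy. Since $\tilde f-f\to0$ uniformly,
\begin{align*}
\int h\phi|\nabla f|^2d\mu&=\int h\phi\,\nabla f\cdot\nabla\tilde f\,d\mu+o(1)\\
&\leq\frac1{1+c_1}\Big(\int\phi|\nabla f|^2d\mu\Big)^{1/2}\Big(\int\phi\,g^2|\nabla\tilde f|^2d\mu\Big)^{1/2}+o(1).
\end{align*}
Combine this with \eqref{e:5.3} and \eqref{e:5.4}, and let $\eps\to0$. We get $J\leq J/(1+c_1)$, a contradiction.
\end{proof}

\subsection{Iteration}
Put $d\mu_L=e^{-|x|/L}d\mu$. This is a finite measure by Theorem \ref{theorem4.1}-(1).

\begin{lem}\label{lemma5.4}
There is $a>0$ such that, for $R\geq1$ and $L\geq CR$, some $U\in H^1_{\mathrm{loc}}(\R^3;\R^3)$ satisfies
\[
|U(x)-x|\leq R,\qquad\int|\nabla U|^2d\mu_L\leq CR^{-2a}\mu_L(\R^3).
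\]
\end{lem}
\begin{proof}
Suppose that $|U-x|\leq r$ with $1\leq r\leq R$, and that $I=\int|\nabla U|^2d\mu_L<\infty$. Consider the balls of radius $K_2r$ centred on $\frac12K_2r\Z^3$. The concentric balls of half the radius cover $\R^3$, and the full balls split into $125$ families of disjoint balls. If $L/R$ is large, then $e^{-|x|/L}$ varies on each ball by a factor at most $1+c_2/2\leq2$.

Call such a ball $B$ \textit{good} if $\mcE_B(U)\leq500\,\mcE_{\frac12B}(U)$. The sets $\frac12B$ with $B$ not good contribute at most $\frac{2\cdot125}{500}I=I/2$ to $I$. So the good balls of one family contribute at least $I/250$. Replace $U$ by $\bar U$ in each of them. By Proposition \ref{prop5.3}, the new weighted energy is at most $(1-c_2/500)I$. By the maximum principle, the new map is within $3K_2r$ of the identity.

Start from $U(x)=x$ and $r=1$, and repeat this step $\lfloor\log R/\log(3K_2)\rfloor$ times.
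\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem5.1}]
Take $U$ from Lemma \ref{lemma5.4}, and $\chi\in C_c^\infty(\R^3)$ with $\sum_{z\in\Z^3}\chi(\cdot-z)^2=1$. The function $f_z=\chi(U/R-z)$ is supported in $B(Rz,CR)$, and
\[
\sum_z\int|\nabla f_z|^2d\mu_L\leq CR^{-2}\int|\nabla U|^2d\mu_L\leq CR^{-2-2a}\sum_z\int f_z^2\,d\mu_L.
\]
So some $f_z\neq0$ satisfies $\int|\nabla f_z|^2d\mu\leq CR^{-2-2a}\int f_z^2d\mu$. By \eqref{e:2.3}, $\lambda_\theta(B(Rz,CR))-E_0\leq CR^{-2-2a}$. By Lemma \ref{lemma2.4}-(2), after enlarging $C$, the same bound holds for every phase and every ball of radius $CR$. For bounded radii the theorem is trivial.
\end{proof}

\section{Spectral Estimates}\label{section6}
Recall that $\mathsf N(E)$ is the limiting number, per unit volume, of Dirichlet eigenvalues not exceeding $E$ in a large cube. The bounds below hold for both the upper and the lower limit.

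\begin{proof}[Proof of Theorem \ref{thm1}]
Part (2) follows from Theorems \ref{theorem3.1} and \ref{theorem5.1}.

For (1), Theorem \ref{theorem4.1} gives the upper bound and $\psi\notin L^2$. For any ground state $\psi$, \eqref{e:2.4} and Theorem \ref{theorem5.1} give
\[
\Big(\frac{\inf_B\psi}{\sup_B\psi}\Big)^2\frac{\pi^2}{R^2}\leq CR^{-2-2a},
\]
which is the lower bound.

For (3), take $R=C\eps^{-1/(2+2a)}$. By (2), every ball of radius $R$ has $\lambda_\theta(B)\leq E_0+\eps$. Packing a large cube with disjoint such balls, we get $\mathsf N(E_0+\eps)\geq cR^{-3}$ by the min-max principle.

Conversely, tile $\R^3$ by cubes of side $R\geq2$, and put $d\mu=\psi^2dx$. Suppose that $f\in H^1$ has compact support and $\mu$-mean zero on every cube. By \eqref{e:2.3}, Theorem \ref{theorem4.1}-(1) and the Poincar\'e inequality for Lebesgue measure, after enlarging $A$,
\[
q_\theta(\psi f)=\int|\nabla f|^2d\mu\geq2R^{-A}\int(\psi f)^2dx.
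\]
There is one linear condition per cube, so $\mathsf N(E_0+R^{-A})\leq R^{-3}$. This proves the upper bound for $\eps\leq2^{-A}$. For the remaining $\eps$ it follows from the boundedness of $V_\theta$.
\end{proof}

\end{document}
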